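\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{df}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Q{\mathbf{Q}}\def\Z{\mathbf{Z}}\def\B{\mathbf{B}}\def\G{\mathbf{G}}
\def\Qbar{\overline{\Q}}\def\OL{\mathcal{O}}\def\OX{\mathscr{O}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Gal{\mathrm{Gal}}
\def\Spec{\operatorname{Spec}}\def\Rep{\operatorname{Rep}}
\def\ad{\operatorname{ad}}\def\tr{\operatorname{tr}}
\def\m{\mathfrak{m}}\def\p{\mathfrak{p}}\def\q{\mathfrak{q}}
\def\PP{\mathcal{P}}\def\WW{\mathcal{W}}\def\YY{\mathcal{Y}}
\def\CC{\mathscr{C}}\def\Sel{\mathscr{S}}
\def\Xtri{X_{\mathrm{tri}}}\def\Rloc{R^{\mathrm{loc}}}
\def\rhobar{\overline{\rho}}\def\eps{\epsilon}\def\hot{\widehat{\otimes}}

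\begin{document}

\title{Regular Galois Representations and the Fontaine--Mazur conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible $n$-dimensional geometric $p$-adic representation of
$\Gal(\Qbar/\Q)$ with distinct Hodge--Tate weights is potentially automorphic if $p>2n+1$.
The same holds over totally real and CM fields unramified at $p$. Nothing is assumed about the
residual representation, self-duality, parity, or the shape of the representation at $p$.
We deduce that the weights satisfy Hodge symmetry, and that complex conjugation has trace $0$
or $\pm1$.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a totally real or CM field, and let
$$\rho:G_F\rightarrow\GL_n(\Qbar_p)$$
be continuous and irreducible. We call $\rho$ \emph{geometric} if it ramifies at only finitely
many primes and is de Rham above $p$. It is \emph{regular} if its Hodge--Tate weights
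$h_{\tau,1}<\dots<h_{\tau,n}$ are distinct for each $\tau:F\to\Qbar_p$. The conjectures of
Fontaine--Mazur~\cite{FM} and Langlands predict that a regular geometric $\rho$ is
\emph{automorphic}, that is, attached to a regular algebraic cuspidal representation of
$\GL_n(\mathbf{A}_F)$. The hypotheses concern only finite places, but the conclusion has
consequences at infinity. Calegari~\cite{Cal1,Cal2} established one of them for $n=2$: if $F$
is totally real, $p>7$ splits completely, and $\rhobar$ satisfies certain local and global
conditions, then $\rho$ is odd. At the end of \cite[\S4]{Cal2} he asked about a second, namely
whether the weight must be parallel when $F$ is imaginary quadratic. For general $n$ this
symmetry of the weights is part of a conjecture of Patrikis~\cite{Pat}. We prove:

\begin{theorem}\label{main}
Let $F$ be a totally real or CM field with Galois closure $\widetilde F$, and let
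$\rho:G_F\to\GL_n(\Qbar_p)$ be irreducible. Suppose that
\begin{enumerate}
\item $\rho$ is geometric and regular.
\item $[\widetilde F(\zeta_p):\widetilde F]>2n$. (For example, $p>2n+1$ is unramified in $F$.)
\end{enumerate}
Then there is a finite extension $F'/F$, Galois over $\Q$ and totally real or CM according as
$F$ is, such that every irreducible constituent of $\rho|G_{F'}$ is automorphic.
\end{theorem}

\begin{theorem}\label{hodge}
Let $\rho$ be as in Theorem~\ref{main}, and let $c$ denote complex conjugation.
\begin{enumerate}
\item There is an integer $w$ with $h_{\tau,i}+h_{\tau c,n+1-i}=w$ for all $\tau$ and $i$.
\item The eigenvalues of Frobenius at unramified primes $v\nmid p$ are algebraic numbers.
\item If $F$ is totally real, then $\tr\rho(c)\in\{0,\pm1\}$ at every real place.
\end{enumerate}
\end{theorem}

\begin{corr}\label{two}
Let $p\ge7$ be unramified in $F$, and let $\rho:G_F\to\GL_2(\Qbar_p)$ be irreducible, geometric
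and regular. If $F$ is totally real, then $\rho$ is totally odd. If $F$ is imaginary quadratic,
then $\rho$ has parallel weight.
\end{corr}

Earlier potential automorphy theorems in dimension $n$ need hypotheses of several kinds. That
of~\cite{BLGGT} requires $\rho$ to be polarizable, odd, residually irreducible and potentially
diagonalizable; see~\cite{BLL} for recent progress on the last condition. Qian~\cite{Qian},
using~\cite{ACC}, removed polarizability when $\rho$ is ordinary and $\rhobar$ has enormous
image. More is known for odd two-dimensional representations of totally real
fields~\cite{SW,Pan,Jiang}. In particular, Thorne~\cite{Th} has recently dispensed with all
hypotheses on $\rhobar$ in the ordinary, potentially Barsotti--Tate case.

Qian's work provides an automorphic $\rho_0$ congruent to $\rho$, after an extension of $F$.
There are three obstacles to passing from $\rho_0$ to $\rho$.

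First, the two representations lie on unrelated components of unrelated local deformation rings.
In \S\S\ref{s:crys}--\ref{s:tri} we show that any two such components are joined, after a finite
extension, by a chain of semi-stable and trianguline families. Chains of this kind go back to the
infinite fern, and were used to propagate automorphy in~\cite{BHS,NT2}. To produce them, we
construct paths of vector bundles on the Fargues--Fontaine curve with no regard for the Galois
action. We then restore that action using Colmez's theorem that $\Qbar_p$ is dense in
$B^+_{\mathrm{dR}}$.

Second, there may be no automorphic forms at all of the weight of $\rho$, so the ``shadow''
representations of~\cite{Cal2} are unavailable. In \S\ref{s:move} we follow instead the Euler
characteristic of a Calegari--Geraghty patched complex~\cite{CG,GN} along the chain. This makes
sense in every weight, because the complex is built from torsion classes.

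Third, $\rhobar$ may be trivial. Like Skinner--Wiles~\cite{SW} and Pan~\cite{Pan}, we replace it
by a point $\eta$ with values in $k((z))$ and large image. The usual deformation rings are too
small to contain such a point. In \S\ref{s:res} we construct one in the \emph{patched} ring,
together with arcs joining it to $\rho_0$ and to $\rho$. The arcs are found approximately after a
base change and then corrected by Newton's method. The idea of making Hensel's lemma uniform
under base change is Thorne's~\cite{Th}. To keep the patched complex finite, we use a
Taylor--Wiles condition which makes sense for any residual Frobenius; it was suggested by
Venkatesh's derived Hecke algebra~\cite{Ven}.

These ingredients are assembled in \S\ref{s:proof}. The necessary local--global compatibility at
$p$ is postponed to \S\ref{s:lgc}. We rely on two recent preprints: the main theorem of
Hevesi~\cite{Hev2}, and the vanishing theorem of A'Campo, Hevesi, Thorne and Whitmore~\cite{AHTW}.

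\begin{remark}[Notation]
The coefficient field $E/\Q_p$ has integers $\OL$, uniformizer $\varpi$ and residue field $k$; we
enlarge it freely. The valuation $v$ has $v(p)=1$. The cyclotomic character $\eps$ has weight $-1$
and reduction $\omega$. Other normalizations are those of~\cite{ACC}. ``Component'' means
irreducible component, and $n\ge2$ unless we say otherwise.
\end{remark}

\section{Connecting crystalline representations}\label{s:crys}

Let $K/\Q_p$ have degree $d$ and residue field of order $q=p^f$. A \emph{weight} is a collection
$h=(h_{\tau,1}<\dots<h_{\tau,n})_{\tau:K\to E}$ of integers. Its \emph{gaps} are the
$h_{\tau,i+1}-h_{\tau,i}$, and we put $\bar h_i=d^{-1}\sum_\tau h_{\tau,i}$. A \emph{lift} is a
continuous $r:G_K\to\GL_n(\OL)$ which is trivial modulo $\varpi$. Let $R^\Box$ be the universal
lifting ring, and $R^h$ its reduced flat quotient for semi-stable lifts of weight $h$. By
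Kisin~\cite[\S3]{Kis}, $R^h$ is equidimensional of dimension $1+n^2+dn(n-1)/2$, and its generic
fibre is formally smooth over the moduli of filtered $(\varphi,N)$-modules. The crystalline
quotient is a union of components and has regular generic fibre. Components are stable under
conjugation by $\GL_n(\OL)$.

The \emph{Frobenius eigenvalues} of a semi-stable $r$ are those of $\varphi^f$ on
$D_{\mathrm{st}}(r)$. A \emph{refinement} is a full $(\varphi,N)$-stable flag; it determines an
ordering $\phi=(\phi_1,\dots,\phi_n)$ of the eigenvalues. It is \emph{non-critical} if its $i$th
step has weights $h_{\tau,1},\dots,h_{\tau,i}$ for all $i,\tau$. Its \emph{slopes} are
$a_i=v(\phi_i)/f-\bar h_i$.

\begin{df}
A semi-stable lift is \emph{Frobenius-generic} if the Jordan blocks of $N$ carry eigenvalues
$b_j,qb_j,q^2b_j,\dots$ with $p,b_1,b_2,\dots$ multiplicatively independent. It is \emph{generic}
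if, moreover, every refinement is non-critical.
\end{df}

Both properties persist under finite extension of $K$. Frobenius-generic lifts are smooth points of
$\Spec R^h[1/p]$, as are lifts with $N$ regular nilpotent. By formal smoothness and Baire's
theorem, every component contains generic lifts, and generic crystalline lifts accumulate at any
crystalline lift.

\begin{theorem}\label{connect}
Let $r$ and $r'$ be generic crystalline lifts of the same weight $h$, each with a refinement whose
slopes are strictly decreasing. Suppose the gaps of $h$ exceed a constant depending only on $n$ and
these slopes. Then, after a finite extension of $K$, $r$ and $r'$ lie on the same component of
$\Spec R^h$.
\end{theorem}

We recall some facts from~\cite{FF}. Put $v_s(\sum[x_m]p^m)=\min(m+s\,v(x_m))$ on
$W(\OL_{\mathbf{C}_p^\flat})[1/p[p^\flat]]$. Fix a rational $s_0<1<ps_0$. Let $\B$ be the
completion for $s\in[s_0,ps_0]$, and $\B'$ the completion for $s=s_0$. There are two maps
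$\B\to\B'$, the inclusion and $\varphi$. With $\xi=p-[p^\flat]$, we have
$\B/\xi^m=B_{\mathrm{dR}}^+/\xi^m$. For an $E$-affinoid algebra $A$, write $\B_A=\B\hot_{\Q_p}A$.
\begin{enumerate}
\item[(B1)] $\varphi-1:\B_A\to\B'_A$ has kernel $A$ and a continuous $A$-linear section.
\item[(B2)] $\varphi-c:\B_A\to\B'_A$ is surjective if $c\in A^\times$ is topologically nilpotent.
\item[(B3)] $\overline K$ is dense in $\B/\xi^m$ (Colmez~\cite{Col}).
\end{enumerate}
Fact (B1) is the computation of the cohomology of the structure sheaf of the curve. For (B2), a
monomial $y=[x]p^m$ is the image of $-\sum_{j\ge0}c^{-j-1}\varphi^j(y)$ if $v(x)\ge1$, and of
$\sum_{j\ge0}c^j\varphi^{-j-1}(y)$ otherwise. In each case the series converges, with norm at most
a constant times the norm of $y$ in $\B'$.

A \emph{bundle over $A$} is a finite projective $\B_A$-module with an isomorphism between its two
pullbacks to $\B'_A$. For $A=E$, these are the vector bundles on the curve $X_E$. Let $\OX(c)$ be
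the line bundle whose sections are the solutions of $\varphi(x)=cx$. Two objects over $E$ are
\emph{homotopic} if, after enlarging $E$, they are two fibres of an object over a connected
affinoid. Gluing affinoids at a point shows that this relation is transitive.

\begin{lemma}\label{surj}
Fix $j\ge2$, and consider pairs $(c,M)$ where $c$ is a topologically nilpotent unit and
$M:\OX^j\to\OX(c)^{j-1}$ is surjective. Any two pairs over $E$ are homotopic, through a family on
which $v(c)$ stays between its two given values.
\end{lemma}

\begin{proof}
Surjectivity may be tested at the points of the Berkovich spectrum of $\B_A$. Suppose first that
the pairs are $(c,M)$ and $(c,M')$. The locus where $(1-z)M+zM'$ is not surjective is closed in
$X_E\times\mathbf{P}^1$ and misses $z=0,1$, so it is finite over $X_E$. On a component dominating
$X_E$, the function $1/z$ is integral over $H^0(X_E,\OX)=E$, so $z$ is algebraic over $E$. The other
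components are finitely many closed points $(x,z_x)$. The residue field of $x$ is complete and
algebraically closed with tilt $\mathbf{C}_p^\flat$, and so has the same value group and residue
field as $\Qbar_p$. Hence there is a finite Galois-stable set of algebraic numbers $\zeta\neq0,1$
such that every bad Berkovich point satisfies
$$|z-\zeta|<\min(|\zeta|,|1-\zeta|)$$
for one of them. Removing these open discs from the closed unit disc leaves a connected affinoid
containing $0$ and $1$.

It remains to give one pair over an annulus in $0<|c|<1$ with coordinate $c$. For a non-zero
topologically nilpotent $x\in\mathbf{C}_p^\flat$, the series
$f_x=\sum_{m\in\Z}c^{-m}[x]^{p^m}$ is a section of $\OX(c)$. At a Berkovich point, the valuations of
its terms are strictly convex in $m$. Thus $f_x$ can vanish only if two consecutive terms have equal
valuation, that is, if $v(c)\in(p-1)p^{\Z}v([x])$. So $f_x$ and $f_{x^{p+1}}$ have no common zero.
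Take $M$ to have $f_x$ on the diagonal and $f_{x^{p+1}}$ just above it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{connect}]
\emph{Step 1: period matrices.} Let $t_i\in\B_E[1/\xi]^\times$ be the period of a crystalline
character of weights $(h_{\tau,i})_\tau$, normalized so that $\varphi(t_i)=\pi_it_i$ with
$\pi_i\in E$. Then $v(\pi_i)=-\bar h_i$, and $t_i/t_j\in\B_E$ for $i<j$. Put
$t=\mathrm{diag}(t_i)$, and let $U$ be the upper unipotent group. A \emph{period datum} over $A$ is
a diagonal matrix $\alpha\in\GL_n(A)$ together with a matrix
$$\Pi=utg,\qquad u\in U(\B_A),\quad g\in\GL_n(\B_A),\qquad \alpha\varphi(\Pi)=\Pi .$$
Here $u$ is not part of the datum; it is determined up to $U(\B_A)\cap tU(\B_A)t^{-1}$. The matrix
$\varphi(g)g^{-1}$ is upper triangular with diagonal $\gamma_i=(\alpha_i\pi_i)^{-1}$. So the columns
of $g^{-1}$ define a flag on the trivial bundle $\OX^n$, with graded pieces $\OX(\gamma_i)$.

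Conversely, a flag with these graded pieces gives such a $g$. Suppose that $\alpha_j/\alpha_i$ is
topologically nilpotent for $i<j$. Then we can solve $\alpha\varphi(utg)=utg$ for $u$, one
superdiagonal at a time, by (B2) with $c=\alpha_j/\alpha_i$. So the flag comes from a period datum.

Choose a basis of $D=D_{\mathrm{cris}}(r)$ adapted to the refinement $D_\bullet$, in which
$\varphi$ is a diagonal matrix $\alpha$ over $E$. The matrix $\Pi$ of the comparison isomorphism
satisfies $\sigma(\Pi)=\Pi\,r(\sigma)$ for $\sigma\in G_K$. Non-criticality says that the Hodge
filtration is the translate of the flag opposite to $D_\bullet$ by an element of $U(K\otimes E)$.
Hence $(\alpha,\Pi)$ is a period datum, with $u$ congruent to that element modulo a high power of
$\xi$. The same applies to $r'$.

\emph{Step 2: a homotopy.} The rank $j$ quotient in the flag of $\Pi$ is the bundle attached to
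$D/D_{n-j}$. Since $r$ is generic, a $\varphi$-stable submodule of $D/D_{n-j}$ of rank $i$ has the
$i$ smallest weights of that quotient. Since the gaps are large, $v(\alpha_i)=\bar h_i+a_i$
increases with $i$. So the normalized Newton number of the submodule exceeds its Hodge number by at
least $a_{n-j+1}+\dots+a_{n-j+i}$. As the slopes decrease, $D/D_{n-j}$ becomes weakly admissible
when $\varphi$ is multiplied by a scalar $b_j$, where $-v(b_j)$ is the mean of the last $j$ slopes.
It is then admissible, so the rank $j$ quotient is $\OX(b_j)^j$. The flag is therefore given by
surjections $\OX^j\to\OX(c_j)^{j-1}$ for $2\le j\le n$, where $c_j=b_{j-1}/b_j$ has positive
valuation.

By Lemma~\ref{surj}, the flags of $r$ and $r'$ are homotopic. Taking determinants identifies the
graded pieces of the family with bundles $\OX(\gamma_i)$, where $\gamma_i$ is a monomial in the
$c_j$. Thus $v(\gamma_i)$ is bounded in terms of $n$ and the slopes. For large gaps,
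$\alpha_j/\alpha_i$ is topologically nilpotent for $i<j$ on the whole family, which therefore lifts
to a family of period data.

Two period data over $E$ with the same flag differ by left multiplication by an upper triangular
matrix in $\GL_n(\B_E)$ which intertwines their Frobenius operators. Its unipotent part $w$ is
removed by the homotopy $\exp(z\log w)$. A diagonal entry $\theta$ satisfies
$\varphi(\theta)=\zeta e\theta$, with $\zeta$ a root of unity and $e\in1+\varpi\OL$. By successive
approximation there is a unit $\theta(z)$ in
$W(\overline{\mathbf{F}}_p)\hot\OL\langle z\rangle$ with $\theta(0)=1$ and
$\varphi\theta(z)=(1+z(e-1))\theta(z)$. This homotopy reduces us to $e=1$. Then $\theta$ is defined
over a finite unramified extension of $K$, over which it merely rescales our basis of $D$. So, after
extending $K$, the period data of $r$ and $r'$ are two fibres of a period datum $(\alpha,utg)$ over
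a connected affinoid $A$.

\emph{Step 3: restoring the Galois action.} Let $\mathfrak a\subset A$ be the ideal of the two
points. Choose $m$ with $\xi^mt_j/t_i\in\B_E$ for all $i,j$, so that the lattice $ut\B_A^n$ depends
only on $u\bmod\xi^m$. Using the ambiguity in $u$, arrange that $u\bmod\xi^m$ has entries in
$K\otimes E$ at both points. By (B3) and the open mapping theorem, there is $u'\in U(\B_A)$, as close
to $u$ as we like and congruent to it modulo $\mathfrak a$, such that $u'\bmod\xi^m$ has entries in
$K'\otimes A$ for a finite extension $K'/K$.

Then $H=(u'tg)^{-1}\alpha\varphi(u'tg)\in\GL_n(\B'_A)$ is close to $1$, and is $1$ modulo
$\mathfrak a$. By (B1) and the contraction principle, $H\varphi(Q)=Q$ has a solution
$Q\in\GL_n(\B_A)$ which is $1$ modulo $\mathfrak a$. Thus $\Pi'=u'tgQ$ is a period datum with the same
two fibres, and the lattice $\Pi'\B_A^n$ is $G_{K'}$-stable. For $\sigma\in G_{K'}$, the matrix
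$\Pi'^{-1}\sigma(\Pi')\in\GL_n(\B_A)$ is fixed by $\varphi$, so it lies in $\GL_n(A)$.

We obtain a continuous representation of $G_{K'}$ over $A$ with fibres $r$ and $r'$. Every fibre is
crystalline of weight $h$, since it has period matrix $\Pi'$ and the $\varphi$-eigenvectors in
$\B_E[1/\xi]$ lie in $B_{\mathrm{cris}}\otimes E$. After enlarging $K'$, the family is trivial modulo
$p$. It then maps a connected affinoid into the smooth space of crystalline lifts, and hence into one
component.
\end{proof}

\section{Linking local deformation rings}\label{s:tri}

Let $\widehat T$ and $\WW$ be the rigid spaces of characters of $(K^\times)^n$ and
$(\OL_K^\times)^n$. A point $\delta\in\widehat T$ is \emph{regular} if no $\delta_i/\delta_j$ with
$i\ne j$ has the form $\prod\tau^{-m_\tau}$ or $\eps\prod\tau^{m_\tau}$ with all $m_\tau\ge0$. The
trianguline variety $\Xtri$ is the Zariski closure, in
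$(\mathrm{Spf}R^\Box)^{\mathrm{rig}}\times\widehat T$, of the set of $(r,\delta)$ such that $r$ has a
triangulation with regular parameter $\delta$. It is equidimensional of dimension
$n^2+dn(n+1)/2$ \cite[Th\'eor\`eme~2.6]{BHS}.

Cohomology of $(\varphi,\Gamma)$-modules in families is computed by a perfect complex in degrees
$[0,2]$, compatibly with base change~\cite{KPX}. By semi-continuity, at every point of $\Xtri$ there
are non-zero maps
\begin{equation}\label{periods}
\mathscr{R}(\delta_1\cdots\delta_i)\longrightarrow\textstyle\bigwedge^iD_{\mathrm{rig}}(r),
\end{equation}
where $\mathscr R$ is the Robba ring. By \cite[Theorem~6.3.13]{KPX}, $r$ also has a triangulation whose
parameter differs from $\delta$ by algebraic characters.

For any integers $h_{\tau,i}$, put $\delta(\phi,h)_i=\mathrm{unr}(\phi_i)\prod_\tau\tau^{-h_{\tau,i}}$.
A non-critical refinement $\phi$ of a lift of weight $h$ gives a triangulation with parameter
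$\delta(\phi,h)$. If the lift is Frobenius-generic, then $\phi_1\cdots\phi_i$ is a simple eigenvalue on
$\bigwedge^iD_{\mathrm{st}}(r)$.

\begin{lemma}\label{nocomp}
Let $r$ be generic of weight $h$, and let $w\in\prod_\tau S_n$. If $(r,\delta(\phi,wh))\in\Xtri$, then
$\phi$ comes from a refinement of $r$, and $w=1$.
\end{lemma}

\begin{proof}
The triangulation just mentioned gives the refinement. The map~\eqref{periods} lands in the
determinant of its $i$th step and respects Hodge filtrations. Non-criticality gives
$\sum_{j\le i}(wh)_{\tau,j}\le\sum_{j\le i}h_{\tau,j}$ for all $i$ and $\tau$, so $w=1$.
\end{proof}

\begin{lemma}\label{smooth}
Let $r$ be Frobenius-generic of weight $h$, with a non-critical refinement $\phi$. Then
$z=(r,\delta(\phi,h))$ is a smooth point of $\Xtri$. Let $h'$ be a weight which is close enough to $h$
in $\WW$ and has large enough gaps. Then the component through $z$ contains the point of a refined
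generic crystalline lift of weight $h'$ with the same slopes.
\end{lemma}

\begin{proof}
Consider framed deformations of $r$ together with its triangulation. The tangent space has dimension
$n^2+dn(n+1)/2+h^2$, where $h^2$ is the dimension of the obstruction space, $H^2$ of the
flag-preserving endomorphisms. Take a first order deformation along which $\delta$ is constant in
$\WW$. It is a successive extension of crystalline objects with strictly increasing weights, so it is
semi-stable. Its flag is determined by the distinct Frobenius eigenvalues. As $r$ is a smooth point of
$\Spec R^h[1/p]$, such deformations form a space of dimension at most $n^2+dn(n-1)/2$. Since
$\dim\WW=dn$, we conclude that $h^2=0$ and that the deformation problem is smooth over $\WW$.

There is an affinoid family of triangulated $(\varphi,\Gamma)$-modules which is versal at $z$. To build
it, start from a neighbourhood of $\delta$ in $\widehat T$ and add one extension at a time, using the
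space of $1$-cocycles in a finite free complex computing the relevant cohomology. Near $z$ it comes
from a family of Galois representations~\cite[Theorem~0.2]{KL}, which we frame. The family is smooth
over $\WW$ near $z$. So regular parameters are dense in it, and it maps to $\Xtri$. In particular
$z\in\Xtri$.

At $z$, the space of maps~\eqref{periods} is one-dimensional, so the same holds nearby. As $\Xtri$ is
reduced, these spaces form line bundles compatible with base change. Their generators satisfy the
Pl\"ucker relations on a dense set, hence identically, and are saturated at $z$. They therefore
triangulate the family over every Artinian neighbourhood of $z$. So the tangent space of $\Xtri$ at $z$
has dimension at most $n^2+dn(n+1)/2$, and $z$ is smooth.

By smoothness over $\WW$, the versal family has a point of weight $h'$ in any given neighbourhood of
$z$. We take a connected neighbourhood on which the slopes, which are valuations of values of $\delta$,
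are constant. That point is semi-stable and non-critical. If the gaps are large, its Frobenius
eigenvalues have widely separated valuations, so it is crystalline with regular parameter. These
properties are open in the space of refined crystalline lifts, so we may perturb it to be generic.
\end{proof}

\begin{df}
Two generic lifts are \emph{adjacent} if they lie on the same component of some $\Spec R^h$, or if they
have refinements whose points lie on the same component of $\Xtri$. They are \emph{linked} if they are
joined by a finite chain of adjacent generic lifts.
\end{df}

Links persist under a finite extension $K'/K$. For the second kind of adjacency, note that the
component is smooth over $\WW$ at some point. So the points where $\delta\circ N_{K'/K}$ is regular are
dense in it, and restriction maps it into the trianguline variety of $K'$.

\begin{theorem}\label{link}
Any two generic lifts become linked over a finite extension of $K$.
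\end{theorem}

\begin{proof}
Let $r,r'$ have weights $h,h'$. Choose Frobenius-generic sums of crystalline characters
$\bigoplus\chi_i$ and $\bigoplus\chi_i'$, where $\chi_i$ has weights $(h_{\tau,i})_\tau$ and $\chi_i'$ has
weights $(h'_{\tau,i})_\tau$. Extend $K$ so that all these characters are trivial modulo $p^2$. The
family $\bigoplus\chi_i\exp(z\log(\chi_i'/\chi_i))$ puts the two sums, with their evident
refinements, on one component of $\Xtri$.

Choose a weight $h_1$ close to $h$ with large gaps. Applying Lemma~\ref{smooth} to $r$ and to
$\bigoplus\chi_i$ gives generic crystalline lifts $r_1$ and $o_1$ of weight $h_1$. Define $r_1'$ and
$o_1'$ similarly. Then $r$ is adjacent to $r_1$, $o_1$ to $o_1'$, and $r_1'$ to $r'$. By symmetry, it is
enough to link $r_1$ to $o_1$.

Reverse the refinements of $r_1$ and $o_1$. This replaces slopes $a_i$ by
$a_{n+1-i}+\bar h_{1,n+1-i}-\bar h_{1,i}$, which decrease strictly because $h_1$ has large gaps. Apply
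Lemma~\ref{smooth} to the reversed refinements, with a common weight $h_2$ close to $h_1$ and with far
larger gaps. The two resulting lifts satisfy the hypotheses of Theorem~\ref{connect}.
\end{proof}

Fix the weight $h^{\mathrm o}_{\tau,i}=2(p-1)i$. A semi-stable lift of this weight with a refinement of
slopes $0$ is crystalline and upper triangular. Such \emph{ordinary} lifts form a single component of
$\Spec R^{h^{\mathrm o}}$. Indeed, conjugation by the torus joins each to its diagonal, and any two
diagonals differ by unramified characters which are trivial modulo $\varpi$.

\section{Moving between components}\label{s:move}

Let $p>n$. Let $F$ be a number field and $\Sigma$ a finite set of finite places containing those above
$p$, with $q_v\equiv1\bmod p$ at the others. Put $\Rloc=\hot_{v\in\Sigma}R_v^\Box$, the residual
representations being trivial.

For $v\nmid p$ in $\Sigma$, fix distinct characters $\chi_{v,1},\dots,\chi_{v,n}$ of $k(v)^\times$ of
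order dividing $p$. Let $R_v^1$ and $R_v^\chi$ be the quotients of $R_v^\Box$ on which inertia has
characteristic polynomial $(X-1)^n$ and $\prod(X-\chi_{v,i})$ respectively. By
\cite[Proposition~3.1]{Tay}, these rings agree modulo $\varpi$, and are equidimensional of dimension
$n^2+1$ with generic points of characteristic zero. Moreover $\Spec R_v^\chi$ is geometrically
irreducible, and each generic point of $\Spec R^1_v/\varpi$ lies on only one component of
$\Spec R^1_v$.

Let $G=\GL_n(F\otimes\Q_p)$, with maximal compact subgroup $K_p$, upper Iwahori subgroup $I$, and
diagonal torus $T$. Let $T_0=T\cap K_p$, and let $T^+$ consist of the elements on which the positive
roots are integral. For $h=(h_v)_{v|p}$, let $V_h$ be the algebraic representation of lowest weight
$\mu(h)=(h_{\tau,i}-i+1)$, and let $V_h^\circ$ be its dual Weyl lattice. A system of eigenvalues of the
operators $[ItI]$, $t\in T^+$, is a character $\psi$ of $T/T_0$. We label it by $\phi$, where
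$\phi_{v,i}=q_v^{i-1}\psi_i(\varpi_v)$.

\begin{df}
A \emph{Hecke complex} over a complete noetherian local ring $S$ is a bounded complex $C$ of finite
projective right $S[[K_p]]$-modules, with $S[[I]]$-linear chain maps
$$[IgI]:C\to C\otimes_{S[[I]]}S[[IgI]].$$
The multiplication rule for $[IgI][Ig'I]$ in the Iwahori--Hecke algebra is to hold up to a homotopy
with values in $C\otimes S[[IgIg'I]]$. An \emph{action} of a complete local $S$-algebra $P$ is a
continuous $S$-algebra map from $P$ to the endomorphisms of $C$ in the homotopy category, commuting with
the $[IgI]$ up to homotopy.
\end{df}

Let $\OL'\supset\OL$ be a complete discrete valuation ring with uniformizer $\varpi$ and arbitrary
residue field. Let $R$ be a power series ring over $\Rloc\hot\OL'$. Define its quotient $R(h)$ by
imposing $R_v^{h_v}$ for $v|p$ and $R_v^1$ for $v\nmid p$, and define $R^\chi(h)$ using $R_v^\chi$
instead. These rings have a dimension $\nu+1$ independent of $h$. We take $E$ so large that the finitely
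many local components below are geometrically irreducible. A component of $\Spec R(h)$ is then a product
$\prod_{v|p}Z_v\times D$, where $D$ records components at the places $v\nmid p$.

Let $S\to P$ be a local map of power series rings over $\OL'$, with $\dim S>\nu$. Let $\overline R$ be a
common quotient of the $\OL'$-algebras $P$ and $R$. We use it to regard closed subsets of
$\Spec\overline R$ as subsets of either spectrum. Let $C$ and $C^\chi$ be Hecke complexes over $S$ with
actions of $P$, isomorphic modulo $\varpi$. Put $M(h)=H^*(C\otimes_{\OL[[I]]}V_h^\circ)$, and define
$M^\chi(h)$ similarly. Assume that, for every $h$:
\begin{enumerate}
\item[(H1)] $M(h)[1/p]$ is supported on $\Spec\overline R\cap\Spec R(h)$. If a closed point $x$ and a
system $\phi$ occur in it together, then $\phi_v$ is an ordering of the Frobenius eigenvalues of $x_v$.
The same holds for $M^\chi(h)$ and $R^\chi(h)$.
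\item[(H2)] $M(h)/\varpi$ has dimension at most $\nu$.
\end{enumerate}
For a component $Z$ of $\Spec R(h)$, let $m_h(Z)$ be the alternating sum of the lengths of the $M^i(h)$
at its generic point. (It is $0$ if $Z\not\subset\Spec\overline R$.) For a collection $r=(r_v)_{v|p}$ of
generic lifts, write $m(r,D)=m_h(\prod Z_v\times D)$, where $Z_v$ is the component containing $r_v$.

\begin{theorem}\label{move}
Let $r^0$ and $r^1$ be collections of generic lifts. Suppose that, for each $v|p$, both $r_v^0$ and
$r_v^1$ are linked to a generic ordinary lift $o_v$ of weight $h^{\mathrm o}$. If $m(r^0,D)\ne0$ for
one $D$, then $m(r^1,D)\ne0$ for every $D$.
\end{theorem}

\begin{proof}
\emph{Step 1: Noether normalization.} By induction on the highest weight, each irreducible mod $\varpi$
representation $\sigma$ of $K_p$ lies in the triangulated category generated by the
$V_h^\circ/\varpi$. The index $[K_p:I]$ is prime to $p$. So (H2) shows that
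$H^*(C\otimes_{\OL[[K_p]]}\sigma)$ has dimension at most $\nu$ over $S$. By prime avoidance, there is a
flat map $\Lambda=\OL'[[y_1,\dots,y_\nu]]\to S$ over which these finitely many modules are finite. The
minimal complex of projective pseudocompact $\Lambda[[K_p]]$-modules homotopy equivalent to $C$ then has
finitely generated terms. The same holds for $C^\chi$. Transporting the operators, we may assume
$S=\Lambda$. Let $\YY$ be its rigid generic fibre. Rigid spaces are now taken over $\OL'[1/p]$.

\emph{Step 2: Euler characteristics of fibres.} Let $x$ be a geometric point of
$(\mathrm{Spf}P)^{\mathrm{rig}}$, with image $y\in\YY$. Let $e_h(x,\phi)$ be the Euler characteristic of
the generalized $(x,\phi)$-eigenspace in the cohomology of the fibre of $C\otimes V_h$ at $y$. That fibre
is a Koszul complex on parameters at $y$. So the associativity formula for multiplicities gives
\begin{equation}\label{assoc}
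\sum_\phi e_h(x,\phi)=\sum_{Z\ni x}m_h(Z)\,\iota(Z,x),
\end{equation}
where the Samuel multiplicities $\iota(Z,x)$ are positive.

Let $\widehat T$, $\WW$ and $\Xtri$ now denote products over $v|p$, and let $B\subset G$ be the upper
Borel subgroup. For a character $\kappa$ of $T$, let $\mathscr A_\kappa$ be the Banach space of functions
on $BI$ with $f(bg)=\kappa(b)f(g)$ which are analytic of a fixed small radius. The monoid $IT^+I$ acts by
right translation. Fix $t_0$ on which all positive roots are divisible by $p$. Then $U=[It_0I]$ is
compact on $C\otimes\mathscr A_\kappa$.

Let $\kappa$ vary in $\WW$, extended trivially on chosen uniformizers. The eigenvariety construction
\cite[\S\S3--4]{Han} gives coherent sheaves $\mathscr M^i$ on
$(\mathrm{Spf}P)^{\mathrm{rig}}\times\widehat T$. Locally on $\YY\times\WW$, they are the cohomology of the
bounded slope parts of $C\otimes\mathscr A_\kappa$, which are perfect complexes. An eigensystem $\psi$ in
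weight $\kappa$ is placed at
$$\delta=\psi\kappa^{-1}\cdot(1,\eps^{-1},\dots,\eps^{1-n}),$$
which is unchanged by unramified twists of $\kappa$. For $\kappa=\mu(h)$ this point is $\delta(\phi,h)$.
The support of $\mathscr M^*$ is finite over the Fredholm hypersurface of $U$ on the terms of the complex.
Since the normalized operators have norm at most one,
\begin{equation}\label{integral}
v\big((\delta_{v,1}\cdots\delta_{v,i})(\varpi_v)\big)\ge0\quad\text{on the support.}
\end{equation}
Define $e(x,\delta)$ as before. For a component $Z$ of the support of dimension $\nu+\dim\WW$, define
$m(Z)$ as before. Again $e(x,\delta)$ is a combination, with positive coefficients, of the $m(Z)$ for
$Z\ni(x,\delta)$.

\emph{Step 3: the Weyl character formula} (compare~\cite{Urb}). We claim that
\begin{equation}\label{weyl}
e_h(x,\phi)=\sum_{w\in\prod_\tau S_n}\mathrm{sgn}(w)\,e\big(x,\delta(\phi,wh)\big).
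\end{equation}
Let $t\in t_0T^+$ and $g\in ItI$. Then $g$ contracts $B\backslash BI$, so it has a fixed point there and
is $I$-conjugate to an element $t'\in tT_0$. Its trace on $\mathscr A_\kappa$ is
$\kappa(t')/\prod(1-\tau\alpha(t'))$, the product being over embeddings $\tau$ and positive roots
$\alpha$. Weyl's formula now gives
$$\tr(g|V_h)=\sum_w\mathrm{sgn}(w)\tr(g|\mathscr A_{\mu(wh)}).$$
For $a\in P$, $t\in T^+$ and $j\ge1$, the operator $a[ItI]U^j$ is given on each term of $C$ by a matrix of
measures on $Itt_0^jI$. Integrating, we obtain the same identity for the alternating traces of this
operator on the fibres at $y$. Multiply by $X^j$ and sum over $j$. The resulting series are meromorphic in
$X$, and their residues at $X=u^{-1}$ give the alternating traces of $a[ItI]$ on the generalized
$u$-eigenspaces of $U$ in cohomology. These spaces are finite-dimensional, so~\eqref{weyl} follows from
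linear independence of characters.

\emph{Step 4: the components with $m(Z)\neq0$.} Let $\mathfrak X^p$ be the reduced generic fibre of the
factor of $R(h)$ made up of the $R_v^1$ and the power series variables. We claim that such a $Z$ is a
component of $\Xtri\times\mathfrak X^p$. The dimensions agree, so only containment is at issue.

The image of $Z$ in the Fredholm hypersurface is a component, and hence is itself a Fredholm
hypersurface~\cite[\S4]{Con}. So the image of $Z$ in $\YY\times\WW$ is Zariski open, and $Z$ has a point of
algebraic weight. Take an affinoid neighbourhood of that point which is finite over a connected affinoid
of $\YY\times\WW$. Slopes are bounded on it. Algebraic weights with large gaps accumulate at every
algebraic weight. Hence the points $(x,\delta(\phi,h))$ which lie on no other component, and for which the
gaps of $h$ are large compared with the slopes, are Zariski dense in $Z$.

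At such a point, \eqref{integral} kills the terms $w\ne1$ of~\eqref{weyl}, so $e_h(x,\phi)\ne0$. By (H1),
$x\in\Spec\overline R\cap\Spec R(h)$, and $\phi$ orders the Frobenius eigenvalues. For such gaps and
slopes, a semi-stable lift is crystalline, $\phi$ is non-critical by weak admissibility, and
$\delta(\phi,h)$ is regular. So the space of these refined lifts is contained in $\Xtri$ over $E$, hence
also over $\OL'[1/p]$. This proves the claim.

\emph{Step 5: following a link.} Choose a point $x^p\in\mathfrak X^p$ lying on $D$ and on no other
component. Let $x=(r,x^p)$ with $r$ generic. By Step~4, Lemma~\ref{nocomp} and~\eqref{weyl},
$e_h(x,\phi)$ vanishes unless $\phi$ comes from a refinement, and in that case it equals
$e(x,\delta(\phi,h))$.

Any two refinements are joined by transpositions of neighbouring eigenvalues whose ratio is not $1$ or
$q_v^{\pm1}$. The intertwining elements of the Iwahori--Hecke algebra identify the corresponding
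generalized eigenspaces. So $e_h(x,\phi)$ is the same for all refinements. By~\eqref{assoc} and
Lemma~\ref{smooth}, we conclude that $m(r,D)\ne0$ if and only if $m(Z)\ne0$, where $Z$ is the unique
component of $\Xtri\times\mathfrak X^p$ through $(x,\delta(\phi,h))$ and $\phi$ is any refinement. Thus the
non-vanishing of $m(r,D)$ is unaffected when one $r_v$ is replaced by an adjacent lift.

\emph{Step 6: changing $D$.} It remains to show that the non-vanishing of $m(o,D)$ is independent of $D$.
This is Taylor's argument~\cite{Tay}, in the form of \cite[\S6.3]{ACC}. Take the summands of
$M(h^{\mathrm o})$ and $M^\chi(h^{\mathrm o})$ on which the normalized operator $U$ is invertible. By (H1),
their alternating cycles of dimension $\nu+1$ have the form
$$\sum_Dm_D\,[Z^{\mathrm o}\times D]\qquad\text{and}\qquad m^\chi\,[Z^{\mathrm o}\times D^\chi],$$
where $Z^{\mathrm o}$ is the ordinary component and $D^\chi$ is the unique component away from $p$.
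Intersecting either cycle with $\varpi=0$ gives the alternating $\nu$-dimensional cycle of the ordinary
cohomology of the complex modulo $\varpi$. So the two intersections agree. A generic point of the special
fibre of $Z^{\mathrm o}\times D$ lies on $Z^{\mathrm o}\times D^\chi$, and on no other
$Z^{\mathrm o}\times D'$. Hence $m_D\ne0$ if and only if $m^\chi\neq0$. Finally, by Step~5 and the analogue
of~\eqref{assoc} for the ordinary summand, $m_D\ne0$ if and only if $m(o,D)\ne0$.
\end{proof}

\section{Changing the residual representation}\label{s:res}

From now on $F$ is an imaginary CM field, Galois over $\Q$, with $[F(\zeta_p):F]>2n$. Put
$F_\infty=F(\zeta_{p^\infty})$. Let $\rho_0,\rho_1:G_F\to\GL_n(\OL)$ be geometric, with the same reduction
$\rhobar$, and absolutely irreducible on $G_{F_\infty}$. Assume that the elements with distinct eigenvalues
are dense in $\rho_0(G_{F_\infty})$.

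An \emph{admissible extension} replaces $F$ by $FL$, where $L/\Q$ is a solvable Galois extension, totally
real or CM, and linearly disjoint from a prescribed number field. We prescribe that field so that the images
of $G_F$ under $\eps$ and the representations constructed so far, taken together, do not shrink. This is
possible because compact $p$-adic Lie groups have open Frattini subgroups. The completions of $L$ at finitely
many primes can be made as large as we like \cite[Lemma~4.1.2]{CHT}.

Let $A_0=\OL\times_k\OL$ and $A=A_0[[z]]$, with maximal ideal $\m$. Thus $\Spec A$ consists of two copies of
$\Spec\OL[[z]]$ glued along $\Spec k[[z]]$. Put $J_{a,b}=z(p^a,z^b)$, and regard
$\varrho_0=(\rho_0,\rho_1)$ as a representation over $A_0\subset A$.

\begin{lemma}\label{approx}
There is an integer $C$ such that, for every $M>2C$, after an admissible extension there is a lift
$\varrho:G_F\to\GL_n(A/J_{M,M})$ of $\varrho_0$ with the following properties.
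\begin{enumerate}
\item For each $X\in\mathfrak{sl}_n(k)$, some $g\in G_{F_\infty}$ has $\varrho(g)\equiv1+zX\bmod z\m$.
\item Let $\mathcal N$ be a finite $A/\m^{2C+1}$-module. Then $\m^C$ kills
$H^0(F,\ad\varrho(1)\otimes\mathcal N)$. It also kills every class
$c\in H^1(F,\ad\varrho(1)\otimes\mathcal N)$ such that $\tr(c(g)\varrho(g))=0$ for all $g\in G_{F_\infty}$.
\end{enumerate}
These properties persist under further admissible extensions.
\end{lemma}

\begin{proof}
Choose new primes which split in $F(\rhobar,\zeta_p)$. Corestricting Kummer classes from this field gives a
cocycle with values in $\ad^0\rhobar$ whose values on the inertia groups at these primes generate
$\mathfrak{sl}_n(k)$. It defines a lift modulo $z\m$ satisfying (1).

There are finitely many further obstructions, each in $H^2(F,\ad\rhobar)$. Such a class can be killed by
admissible extensions, as in \cite[\S2]{Qian}. First kill its finitely many non-zero localizations. It then
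pairs with everywhere locally trivial classes in $H^1(\ad\rhobar(1))$, and these are inflated from
$\Gal(F(\rhobar,\zeta_p)/F)$. From an admissible extension of degree divisible by $p$, corestriction of such
classes is zero. By Poitou--Tate duality, our class dies in that extension.

For (2), let $\mathfrak B$ be the image of $A[G_{F_\infty}]$ under $\varrho$. Products of two elements of
$\mathfrak{sl}_n$ span $M_n$, so (1) gives $\mathfrak B\supset z^2M_n$. Irreducibility of $\rho_0$ and $\rho_1$
gives $p^aM_n\subset\mathfrak B+zM_n$ for a fixed $a$. Hence $\mathfrak B\supset bM_n$ for $b=z^2$ and for
$b=p^{2a}$.

Extend $g\mapsto c(g)\varrho(g)$ to a derivation $\partial:A[G_{F_\infty}]\to M_n(\mathcal N)$; by hypothesis
it has trace zero. We use Carayol's argument. If $\varrho(x)=0$, then
$\tr(\partial(x)\varrho(x'))=\tr\partial(xx')=0$ for all $x'$, so $b\partial(x)=0$. Thus $b\partial$ descends
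to a derivation $\partial'$ of $\mathfrak B$. The map $x\mapsto b\partial'(bx)$ is a derivation of $M_n$, hence
is inner, and it extends $b^2\partial'$. So $b^3c$ is inflated from $\Gal(F_\infty/F)$. Multiplication by $b$
carries the $G_{F_\infty}$-invariants of $M_n(\mathcal N)$ into the scalars, and
$H^*(\Gal(F_\infty/F),\mathcal N(1))=0$ because $\omega\ne1$. So $b^4$ kills $c$, and likewise kills $H^0$.
Choose $C$ with $\m^C\subset(z^8,p^{8a})$.
\end{proof}

Fix $M$, large in terms of $C$ as specified below. Let $\Sigma$ be a $\Gal(F/\Q)$-stable finite set containing
the places above $p$ and those where $\varrho$ ramifies. The representations $\varrho$ and $\varrho_0$ agree on
an open subgroup. So, after further admissible extensions, we may assume:
\begin{enumerate}
\item[(P1)] For $v\in\Sigma$, $\varrho|G_{F_v}=\varrho_0|G_{F_v}$, and this representation is residually
trivial. It is semi-stable if $v|p$. If $v\nmid p$, it is unipotently ramified and $q_v\equiv1\bmod p$.
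\item[(P2)] $F^+$ has at least five places above $p$. Every prime which ramifies in $F$ or lies below $\Sigma$
splits in an imaginary quadratic subfield of $F$.
\end{enumerate}
The last condition is obtained by adjoining three imaginary quadratic fields, as in \cite[\S6.5]{ACC}.

Suppose we are given, for each $N$, an ordered set $Q_N$ of $s$ places with $q_v\equiv1\bmod p^{3N}$. We require
that they lie above distinct primes which split completely in $F$ and are not below $\Sigma$. For $v\in Q_N$,
fix a Frobenius element $\phi_v$ and a generator $\tau_v$ of tame inertia, and introduce variables
$y_{v,0},\dots,y_{v,n-1}$. We impose on a deformation $\rho$ the condition
\begin{equation}\label{TW}
\rho(\tau_v)=1+\sum_{j=0}^{n-1}y_{v,j}\,\rho(\phi_v)^j .
\end{equation}
Over a given Artinian ring, and for $N$ large, the right side has order dividing $q_v-1$. So $\rho(\phi_v)$ and
$y_v$ can be chosen freely: the local problem is smooth, whatever $\rhobar(\phi_v)$ may be.

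Fix a non-principal ultrafilter on the integers $N$, and let $\G$ be the ultrapower of $G_F$. Let $\Gamma_N$ be
the Galois group over $F$ of the maximal pro-$p$ extension of $F(\rhobar,\zeta_p)$ unramified outside
$\Sigma\cup Q_N$. The number of generators of $\Gamma_N$ is bounded. So for each $j$, the ultraproduct of the
quotients of the $\Gamma_N$ by the $j$th Frattini subgroups of these pro-$p$ groups is finite. Let $\Gamma$ be
the inverse limit over $j$. It is a topologically finitely generated quotient of $\G$. It receives the
$G_{F_v}$ for $v\in\Sigma$, and contains commuting elements $\phi_v,\tau_v$ indexed by a set $Q$ of size $s$.

Put $S_\infty=\OL[[y_{v,j}]]$. Let $R_\infty$ be the $S_\infty$-algebra classifying lifts $\rho$ of $\rhobar$ to
$\Gamma$ which satisfy~\eqref{TW}, together with framings $\beta_v\equiv1$ for $v\in\Sigma$, up to simultaneous
change of basis. The local lifts $\beta_v^{-1}\rho\beta_v$ make it an $\Rloc$-algebra. Put
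$$g=ns-n^2[F^+:\Q].$$

\begin{prop}\label{arc}
If $M$ is large, the sets $Q_N$ can be chosen so that there is a map $R_\infty\to A$ with the following
properties. Let $\p_0$, $\p_1$ and $\eta$ be the kernels of the induced maps to the two copies of $\OL$ at $z=0$,
and to $k[[z]]$.
\begin{enumerate}
\item At $z=0$, the representation is $\varrho_0$ and $y=0$. The local lifts over $A$ are the constant lifts
$\varrho_0|G_{F_v}$, $v\in\Sigma$.
\item Each $\rho(\phi_v)$, $v\in Q$, has distinct eigenvalues at $\p_0$ and at $\eta$. The image of $S_\infty$ in
$k[[z]]$ has fraction field $k((z))$.
\item The map $\sigma\mapsto(\rho_\eta(\sigma^\gamma))_{\gamma\in\Gal(F/\Q)}$ sends $\ker\omega\subset\G$ onto a
Zariski dense subgroup of $\prod_\gamma\GL_n$. Here $\sigma^\gamma$ is the conjugate of $\sigma$ by a fixed lift
of $\gamma$.
\item The fibres of $\Spec R_\infty\to\Spec\Rloc$ have embedding dimension at most $g$ at $\p_0$, and at most
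$g-1$ at $\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the primes.} Let $\mathcal N$ be the Pontryagin dual of $A/\m^{2C+1}$. Consider the finitely many
classes $c\in H^1(G_{F,\Sigma},\ad\varrho(1)\otimes\mathcal N)$ not killed by $\m^C$. For each, Lemma~\ref{approx}
gives $g_c\in G_{F_\infty}$ with $\tr(c(g_c)\varrho(g_c))\ne0$. This trace is unchanged if $g_c$ is multiplied by a
commutator of two elements of $G_{F_\infty}$ on which $\varrho\equiv1\bmod z^{2C+1}$.

Since $\mathfrak{sl}_n$ is perfect, Lemma~\ref{approx}(1) shows that these commutators generate, modulo $\varpi$,
the congruence subgroup of $\SL_n(k[z]/z^{M+1})$ of level $z^{4C+2}$. By compactness, there is a constant $C'$
such that every coset in $\GL_n(k[[z]])$ of the congruence subgroup of $\SL_n(k[[z]])$ of that level contains an
element whose discriminant is non-zero modulo $z^{C'}$. Take $M>C'+9C$, and adjust $g_c$ to have this property.
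By a further small change, make $\rho_0(g_c)$ have distinct eigenvalues. Choose one more element
$g_*\in G_{F_\infty}$ with these last two properties. By Chebotarev's theorem, choose $Q_N$ with Frobenius
elements converging to the $g_c$ and $g_*$. Call the last place $v_*$.

\emph{Step 2: the obstruction theory.} A \emph{solution} over a quotient of $A$ is a triple $(\rho,\beta,y)$ for
the group $\Gamma_N$ which satisfies~\eqref{TW}, has the constant local lifts at $\Sigma$, and has
$$y_{v_*}=(z^{M+1},z^{M+2},0,\dots,0).$$
Thus $\varrho$ gives a solution modulo $J_{M,M}$. We consider only solutions congruent to this one modulo
$J_{M-3C,M-3C}$.

Take a solution over a finite quotient $B$ of $A$ which surjects onto $A/\m^{2C+1}$, with $N$ large. For
$v\in Q_N$, let $\mathscr L_v=[M_n(B)\to M_n(B)\oplus B^n]$, in degrees $0$ and $1$, be the tangent complex of
the local problem~\eqref{TW}. At $v_*$ we omit the summand $B^n$, since $y$ is prescribed there. Put
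$$\Sel=\mathrm{Cone}\Big(C^\bullet(G_{F,\Sigma\cup Q_N},\ad\rho)\oplus\bigoplus_{v\in Q_N}\mathscr L_v
\longrightarrow\bigoplus_{v\in\Sigma\cup Q_N}C^\bullet(F_v,\ad\rho)\Big)[-1].$$
This is represented by a complex of finite free $B$-modules in degrees $1,2,3$. As usual, the obstruction to
lifting a solution across a square-zero ideal $\mathfrak n$ lies in $H^2(\Sel\otimes\mathfrak n)$, functorially in
$\mathfrak n$, and the lifts form a torsor under $H^1$.

Put $\mathfrak a=\m^C$. By Poitou--Tate duality, $H^3(\Sel/\m\mathfrak a^2)$ is dual to
$H^0(F,\ad\varrho(1)\otimes\mathcal N)$. Also $H^2(\Sel/\m\mathfrak a^2)$ is dual to the group of
$c\in H^1(G_{F,\Sigma},\ad\varrho(1)\otimes\mathcal N)$ with $\tr(c(\phi_v)\varrho(\phi_v)^j)=0$ for all $j$ and
all $v\neq v_*$. By construction, $\mathfrak a$ kills both groups. We claim that
\begin{equation}\label{kill}
\mathfrak a^3\text{ kills }H^2(\Sel\otimes\mathcal N')\text{ and }H^3(\Sel\otimes\mathcal N')
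\text{ for every finite $B$-module }\mathcal N'.
\end{equation}
Let $\partial:\mathcal Z=\mathrm{coker}(\Sel^1\to\Sel^2)\to\Sel^3$, with kernel $\mathcal K$. By Nakayama's lemma,
$\mathfrak a$ kills the cokernel of $\partial$. So for $b\in\mathfrak a$ there is $s_b:\Sel^3\to\mathcal Z$ with
$\partial s_b=b$. The map $b-s_b\partial$ sends $\mathcal Z$ to $\mathcal K$, and is multiplication by $b$ on
$\mathcal K$. Applying it to the inclusion $\mathfrak a\mathcal K\subset\m\mathfrak a^2\mathcal Z$ gives
$\mathfrak a^2\mathcal K\subset\m\mathfrak a^2\mathcal K$, so $\mathfrak a^2\mathcal K=0$. The same map shows that
$b\cdot\ker(\partial\otimes\mathcal N')$ lies in the image of $\mathcal K\otimes\mathcal N'$. This
proves~\eqref{kill}.

\emph{Step 3: Newton's method.} Put $e=3C$, and take a solution modulo $J_{a,b}$ with $a,b\ge M$. The obstruction
to lifting it modulo $J_{a,b+e+1}$ maps, under
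$$J_{a,b}/J_{a,b+e+1}\longrightarrow J_{a,b-e}/J_{a,b+1},$$
to the obstruction to lifting its reduction modulo $J_{a,b-e}$ to a solution modulo $J_{a,b+1}$. Both modules are
isomorphic to $A/(p^a,z^{e+1})$, and the map is multiplication by $z^e$. By~\eqref{kill}, the second obstruction
vanishes. So we can increase $b$ by one, changing the solution only within $J_{a,b-e}$. The same argument with
$p$ in place of $z$ increases $a$. Hence for all $a,b$ there are solutions modulo $J_{a,b}$ for all large $N$. By
compactness we obtain $R_\infty\to A$, congruent to $\varrho$ modulo $J_{M-e,M-e}$. Properties (1) and (2) are
immediate.

\emph{Step 4: properties (3) and (4).} By Lemma~\ref{approx}(1), the image of $\rho_\eta$ contains an open subgroup
of $\SL_n(k[[z]])$. The element $\rho_\eta(\tau_{v_*})$ is not scalar, and its determinant has infinite order. So
its conjugates generate a Zariski dense subgroup of $\GL_n$. On the other hand, $\rho_\eta$ is trivial on inertia
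at the other $\Gal(F/\Q)$-conjugates of $v_*$. Using inertia at each conjugate in turn gives (3).

Now restore the summand $B^n$ at $v_*$; then~\eqref{kill} still holds. The local and global Euler characteristic
formulas give $\chi(\Sel)=-g$. Let $\Omega$ be the module of continuous differentials of $R_\infty$ over $\Rloc$.
Then $\mathrm{Hom}(\Omega,k[z]/z^j)=H^1(\Sel\otimes k[z]/z^j)$ has length $gj+O(1)$. So $\Omega$ has rank $g$ at
$\eta$, and similarly at $\p_0$. Present $R_\infty$ as a quotient of $\Rloc[[x_1,\dots,x_a]]$. At either prime,
$a-g$ of the relations have independent differentials. They are therefore part of a regular system of parameters
of the fibre of $\Rloc[[x_1,\dots,x_a]]$, whose local dimension is $a$ at $\p_0$ and $a-1$ at $\eta$. This
gives (4).
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{s:proof}

\subsection*{Reductions}
The constituents of $\rho$ over a Galois extension are conjugate to one another. So it suffices to make one
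constituent automorphic over an imaginary CM field $F'\supset F$ which is Galois over $\Q$. If $F$ is totally real,
we then pass to $F'^+$. A constituent over $F'^+$ either stays irreducible over $F'$ or is induced from $F'$, and
so is automorphic by cyclic descent or automorphic induction.

We may thus assume that $F$ is imaginary and Galois over $\Q$. Suppose $\rho|G_{F_\infty}$ is reducible. Then $\rho$
is fixed by twisting by a non-trivial character of $\Gal(F_\infty/F)$, of order $m$ dividing $n$. So $\rho$ is
induced from a subfield of $F(\zeta_p)$ of degree $m$ over $F$. The hypotheses hold over that field in dimension
$n/m$. Since the case $n=1$ is class field theory, we may assume that $\rho|G_{F_\infty}$ is irreducible. Put
$\rho_1=\rho$, with a lattice for which $\rhobar$ is semi-simple.

We use \cite[Theorem~1.1]{Qian} in the following form, which is what its proof gives; the assertion about
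monodromy is the subject of~\cite{Qian2}.

\begin{theorem}[Qian]
There is a CM Galois extension $L/\Q$, linearly disjoint from any prescribed number field, such that
$\rhobar|G_{FL}$ is the semi-simplified reduction of a representation $\rho_0$ whose semi-simplification is
automorphic. Up to a finite order twist, $\rho_0$ is a summand of the cohomology of a smooth Dwork hypersurface. At
each place above $p$, it is regular and its monodromy operator is regular nilpotent.
\end{theorem}

Replace $F$ by $FL$, and let $\pi$ be the automorphic representation. On any open subgroup, $\rho_0$ is irreducible.
Indeed, a proper subrepresentation would give a proper submodule of the single Jordan block at $v|p$. Its
determinant, an algebraic Hecke character, would then have smaller weight than the purity of $\rho_0$ allows.

The identity component of the Zariski closure of the image of $\rho_0$ contains a regular unipotent element of
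$\GL_n$. So its principal $\SL_2$ acts irreducibly. Principal $\SL_2$'s are conjugate, so every coset of the
identity component contains an element centralizing this $\SL_2$, that is, a scalar. The projective image therefore
has connected semi-simple Zariski closure, containing elements with distinct eigenvalues. After choosing a lattice,
the hypotheses of \S\ref{s:res} hold.

Make an admissible extension so that $\pi$ has Iwahori-fixed vectors everywhere, and so that the $\rho_i|G_{F_v}$ are
semi-stable lifts for $v|p$, of weights $h^i_v$. Choose a generic lift $r_v^i$ on a component containing
$\rho_i|G_{F_v}$. By Theorem~\ref{link}, after another admissible extension both are linked to a generic ordinary
lift. All this persists under further extensions. Moreover $\rho_0|G_{F_v}$, being a smooth point, lies only on the
component of $r^0_v$. Now apply \S\ref{s:res}, with $\Sigma$ containing the places where $\pi$ ramifies. Finally,
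enlarge $E$ as required in \S\ref{s:move}.

\subsection*{Patching}
Let $X_K$ be the locally symmetric space of~\cite{ACC} for $\GL_n/F$, and put $l_0=n[F^+:\Q]-1$. The group $\GL_n(F)$
has no $p$-torsion. Any level has a neat normal subgroup of index prime to $p$, obtained by shrinking it at auxiliary
split places where $q_v$ has order greater than $n$ modulo $p$. These places can be varied, so results stated for neat
levels apply to ours. Under (P2) we have the following result of~\cite{Sch,Hev2}.

\begin{theorem}[Scholze, Hevesi]\label{SH}
Suppose that $K$ is hyperspecial away from places whose residue characteristic splits in an imaginary quadratic
subfield of $F$. Modulo an ideal whose nilpotence degree depends only on $n$ and $[F:\Q]$, the prime-to-$p$ Hecke
algebra of $H^*(X_K,\Z/p^m)$ carries a continuous $n$-dimensional determinant of $G_F$. It is unramified at the places
$v\nmid p$ where $K$ is hyperspecial. At every $v\nmid p$, it is given by the action of the Bernstein centre under the
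local Langlands correspondence.
\end{theorem}

The Hochschild--Serre spectral sequence extends this to twisted coefficients. As $p>2n$, we may identify determinants
with pseudocharacters. Let $\PP_N$ and $\PP$ be the pseudodeformation rings of $\tr\rhobar$ for $\Gamma_N$ and $\Gamma$.

For a tame level $U$, let $\CC(U)$ be the tensor product over $\GL_n(F)$ of a free resolution of $\Z$ with
$\OL[\GL_n(\mathbf A_F^\infty)/U]$. It has strictly commuting actions of $G$ and of the Hecke algebra of $U$. It is a
perfect complex of $\OL[K_p]$-modules, and computes the homology of the $X_{UK'}$ for open $K'\subset K_p$. Let $K^p$ be
Iwahori at the places $v\nmid p$ of $\Sigma$, and hyperspecial elsewhere.

Put $\OL_N=\OL/p^N$ and $S_N=\OL_N[y]/(y)^N$. For $v\in Q_N$, let $U_v$ be the kernel of the map from the Iwahori
subgroup onto $(\Z/p^{2N})^n$. Since $p^{3N}$ divides $q_v-1$, the quadratic relations in the Hecke algebra of $U_v$ over
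$\OL_N$ become $T_s^2=1$. So that algebra is the group algebra of $(\Z\times\Z/p^{2N})^n\rtimes S_n$. Write $X_{v,i}$ and
$\sigma_{v,i}$ for the generators corresponding to $\phi_v$ and $\tau_v$. Taking products over $v\in Q_N$ gives a tame
level $U_N$ and a group $\mathsf T\rtimes W$, where $\mathsf T$ has torsion subgroup $\Delta$. Let
$B_N=S_N[X_{v,i}^{\pm1}]$, and define a $W$-equivariant map
$$\OL_N[\mathsf T]\to B_N,\qquad X_{v,i}\mapsto X_{v,i},\quad\sigma_{v,i}\mapsto1+\sum_jy_{v,j}X_{v,i}^j .$$
Set
$$\CC_N=\big((\CC(U_N)/p^N)\otimes_{\OL_N[\mathsf T]}B_N\big)^W .$$

\begin{lemma}
The complex $\CC_N$ is perfect over $S_N[K_p]$, and $\CC_N/(y)=\CC(K^p)/p^N$. The tensor product defining it is the
derived one.
\end{lemma}

\begin{proof}
Each term $\mathcal F$ of $\CC(U_N)/p^N$ is free over $\OL_N[\Delta\times K_p]$. The ring $B_N$ is flat over $S_N$, and
$B_N/(y)=\OL_N[\mathsf T/\Delta]$. So the derived reduction of $\mathcal F\otimes^{\mathbf L}B_N$ modulo $(y)$ is the
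free $\OL_N[K_p]$-module $\mathcal F_\Delta$, in degree $0$. As $(y)$ is nilpotent, $\mathcal F\otimes^{\mathbf L}B_N$ is
a free $S_N[K_p]$-module in degree $0$. Taking $\Delta$-coinvariants gives Iwahori level at $Q_N$. The order of $W$ is
prime to $p$, and averaging over $W$ is the projection to hyperspecial level. Finally, perfectness lifts along a
nilpotent ideal.
\end{proof}

Complete $\CC_N$ over $S_N[[K_p]]$, take its summand at the maximal ideal of the unramified Hecke algebra given by
$\rhobar$, dualize, and take a minimal model. This gives a Hecke complex over $S_N$. By the lemma, its ranks are bounded
independently of $N$. The ring $\PP_N$ is topologically generated by a bounded number of Frobenius traces. Let a fixed
power series ring $P_\infty$ over $S_\infty$ act through the corresponding Hecke operators, less constants. It surjects
onto $\PP_N[[y]]$.

All the differentials, operators and homotopies are matrices of bounded size with entries in compact modules. So we can
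take their limits along the ultrafilter, as in~\cite{GN}. We obtain a Hecke complex $C_\infty$ over $S_\infty$, with an
action of $P_\infty$, and a surjection $P_\infty\to\PP[[y]]$. Twisting the coefficients by the characters $\chi_v^{-1}$ of
the Iwahori subgroups gives $C_\infty^\chi$, isomorphic to $C_\infty$ modulo $\varpi$. Let $M_\infty(h)$ and
$M_\infty^\chi(h)$ be their cohomology at level $I$ with coefficients in $V_h^\circ$.

Modulo an open ideal of $S_\infty$, the cohomology of these complexes is computed by spectral sequences, in a bounded
range of degrees, from cohomology of the spaces $X_K$ at level $N$. This has the following consequence.
\begin{enumerate}
\item[(T)] Suppose that a sequence of Hecke operators is nilpotent of bounded order on the cohomology at level $N$. Then
its limit is nilpotent on the patched cohomology.
\end{enumerate}
By (T) and Theorem~\ref{SH}, the patched modules are supported on $\Spec\PP[[y]]$. On their supports, inertia at the
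places $v\nmid p$ of $\Sigma$ has the characteristic polynomials defining $R_v^1$ and $R_v^\chi$ respectively. For
$v\in Q$, the difference of the two sides of~\eqref{TW} is nilpotent. That difference commutes with $\rho(\phi_v)$, so it
vanishes at every point where $\rho(\phi_v)$ has distinct eigenvalues.

The complex $(C_\infty/(y))\otimes V_h$ computes the $\rhobar$-part of $H^*(X_{K^pI},V_h)$, and its support consists of
the pseudocharacters of the eigensystems occurring there. By the theorems of Franke and Borel--Wallach, as in the proof of
\cite[Theorem~2.4.10]{ACC}, an eigensystem whose Galois representation is irreducible is cuspidal. It occurs only in a
range of $l_0+1$ consecutive degrees.

\begin{prop}\label{lgc}
For each $v|p$ there is a closed subset $Y_v\subset\Spec R_v^\Box/\varpi$, of dimension at most
$n^2+[F_v:\Q_p]n(n-1)/2$, with the following property. Let $\q$ be a prime of $R_\infty$, contained in $\p_0$ or $\eta$,
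which lies over the support of $M_\infty(h)$ or $M^\chi_\infty(h)$.
\begin{enumerate}
\item If $p\notin\q$, then $\q$ lies over $\Spec R_v^{h_v}$. The only eigenvalue at $\q$ of the centre of the
Iwahori--Hecke algebra at $v$ is the one given by the Frobenius eigenvalues.
\item If $p\in\q$, then $\q$ lies over $Y_v$.
\end{enumerate}
\end{prop}

This is proved in \S\ref{s:lgc}.

\subsection*{From $\rho_0$ to $\rho_1$}
We recall some facts from~\cite{WE}. The representations of the universal Cayley--Hamilton algebra form an affine scheme
$\Rep(\Gamma)$ of finite type over $\PP$. Its completion at $\rhobar$ is the lifting ring, and it is a
$\mathrm{PGL}_n$-torsor over the absolutely irreducible locus.

Let $\p$ be $\p_0$ or $\eta$. The representation at $\p$ is absolutely irreducible, and $\p$ has the same residue field in
$R_\infty$ as in $S_\infty$. Moreover $R_\infty/\p$ is finite over $S_\infty$. So the completion $\widehat R_{\infty,\p}$
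may be computed on the finite type scheme. It is therefore a power series ring in $f=n^2|\Sigma|-1$ variables over the
quotient of $\widehat P_{\infty,\p}$ defined by $\PP$ and~\eqref{TW}. By Proposition~\ref{arc}(2), the completed patched
modules are supported on that quotient. We adjoin these $f$ variables to the completions at $\p$ of $S_\infty$, of
$P_\infty$ and of the complexes. If $\Rloc(h)$ denotes the quotient of $\Rloc$ defined as in \S\ref{s:move}, then
\begin{equation}\label{num}
\dim\Rloc(h)+g=\dim S_\infty+f-l_0 .
\end{equation}

Take $\p=\p_0$ and $h=h^0$. The completed complex is non-zero because of $\pi$, and its minimal model has length at most
$l_0$. By Proposition~\ref{arc}(4), $\widehat R_{\infty,\p_0}$ is a quotient of a power series ring in $g$ variables over
the completion of $\Rloc$ at the point given by $\rho_0$. By Proposition~\ref{lgc} and~\eqref{num}, the cohomology has
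codimension at least $l_0$. By \cite[Lemma~6.2]{CG}, it is concentrated in one degree, and is Cohen--Macaulay of
codimension exactly $l_0$. So its support is a union of components of the power series ring over the completion of
$\Rloc(h^0)$.

Each such component contains the whole fibre over the point given by $\rho_0$. By Proposition~\ref{arc}(1), that fibre
contains the germ of the first copy of $\Spec\OL[[z]]$. Hence there is a prime $\mathfrak c$ of $R_\infty$ with these
properties:
\begin{enumerate}
\item $V(\mathfrak c)$ contains the image of that copy of $\Spec\OL[[z]]$, so $\mathfrak c\subset\eta$.
\item $V(\mathfrak c)$ has dimension $\dim\Rloc(h^0)+g$, and dominates a component of $\Spec\Rloc(h^0)$ whose factors at
$v|p$ are those of the $r^0_v$.
\item $M_\infty(h^0)$ has non-zero Euler characteristic at the prime below $\mathfrak c$.
\end{enumerate}

Now take $\p=\eta$, which lies over the closed point of $\Rloc$. Let $S$ and $P$ be the completions of $S_\infty$ and
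$P_\infty$, with the $f$ variables adjoined, and put $\overline R=\widehat R_{\infty,\eta}$. Choose a coefficient ring
$\OL\subset\OL'\subset S$ with residue field $k((z))$. By Proposition~\ref{arc}(4), $\overline R$ is a quotient of a power
series ring $R$ in $g-1$ variables over $\Rloc\hot\OL'$.

Base change $C_\infty$ to $S[[K_p]]$. Modulo each open ideal, $P_\infty\otimes S$ acts through an Artinian ring. The
idempotents belonging to $\eta$ cut out a summand $C$ in the homotopy category. This is a Hecke complex over $S$ with an
action of $P$, whose cohomology is the completion of that of $C_\infty$. Define $C^\chi$ likewise. Proposition~\ref{lgc}
gives (H1) and (H2).

A minimal prime of $\overline R$ over $\mathfrak c$ shows that $m(r^0,D)\ne0$ for some $D$. By Theorem~\ref{move},
$m(r^1,D)\ne0$ for every $D$, and in particular for one containing the $\rho_1|G_{F_v}$, $v\nmid p$. The second copy of
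$\Spec\OL[[z]]$ passes through $\eta$ and has the constant local lifts $\rho_1|G_{F_v}$. So its generic point lies over
the support of $M_\infty(h^1)$. As the support is closed, so does $\p_1$. But $y=0$ at $\p_1$. By Nakayama's lemma, the
eigensystem of $\rho_1$ occurs in $H^*(X_{K^pI},V_{h^1})$. Since $\rho_1$ is irreducible, it is automorphic. This proves
Theorem~\ref{main}. \qed

\section{Applications to Hodge numbers and complex conjugation}

\begin{proof}[Proof of Theorem~\ref{hodge} and Corollary~\ref{two}]
The proof of Theorem~\ref{main} attaches to each constituent of $\rho|G_{F'}$ a cuspidal representation whose weight
matches its Hodge--Tate weights. By Clozel's purity lemma \cite[Lemme~4.9]{Clo}, each constituent satisfies (1) for some
integer $w$. The constituents are conjugate, and $c$ is central in $\Gal(F'/\Q)$, so $w$ is the same for all of them. This
gives (1). Part (2) follows from the algebraicity of Hecke eigenvalues~\cite{Clo}, applied to a power of Frobenius.

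If $F$ is totally real, Caraiani and Le Hung~\cite{CLH} show that $c$ has trace $0$ on a constituent of even dimension,
and trace $\pm1$ on one of odd dimension. A constituent of odd dimension has $w/2$ among its weights, so by regularity
there is at most one. This gives (3). The corollary is the case $n=2$.
\end{proof}

\begin{corr}
Let $p>2n+1$, and let $\rhobar:G_\Q\to\GL_n(\overline{\mathbf F}_p)$ be irreducible. If the dimensions of the two
eigenspaces of $\rhobar(c)$ differ by more than one, then $\rhobar$ has no regular geometric deformations. \qed
\end{corr}

\begin{remark}
The paper~\cite{CLH} rests on Arthur's classification for symplectic groups. We use it only for Theorem~\ref{hodge}(3)
and the last corollary, and only when $n>2$. For $n=2$, the oddness of Hilbert modular forms is classical.
\end{remark}

\section{Some remarks on the hypotheses}

The full strength of the inequality $[\widetilde F(\zeta_p):\widetilde F]>2n$ is needed to make the integer $M_\ell$ in
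Theorem~\ref{vanish} a unit at $\eta$. We have also used its consequences that $\omega\ne1$, that $p>2n$, and that
$\GL_n(F)$ has no $p$-torsion. The results of \S\S\ref{s:crys}--\ref{s:tri} hold for every $p$. Regularity is essential to
the method. In particular, we prove nothing about even two-dimensional representations with equal Hodge--Tate weights.

\section{Local--global compatibility at irreducible points}\label{s:lgc}

We prove Proposition~\ref{lgc} by the degree shifting method of \cite{ACC,CN,Hev1}. Its extension to Eisenstein maximal
ideals is due to~\cite{AHTW}, where a closely related result for torsion classes is proved. We give the argument because
we need control of the special fibre. Irreducibility at $\q$ allows it to be much shorter.

Let $\widetilde X$ denote a locally symmetric space for the quasi-split group $U(n,n)$ over $F^+$. Its complex dimension
is $\mathsf d=n^2[F^+:\Q]$, and $\dim X_K=\mathsf d-1$. For a prime $\ell$ split in $F$, let $\Delta_\ell$ be the spherical
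Hecke operator $\prod_{w|\ell}\prod_{i\ne j}(X_{w,i}/X_{w,j}-\ell)$. Here $w$ runs over places of $F^+$, and
$X_{w,1},\dots,X_{w,2n}$ are the Satake parameters. Put $M_\ell=\prod_{m=1}^{2n}(\ell^m-1)$.

\begin{theorem}[{\cite[\S2]{AHTW}}]\label{vanish}
There is an integer $a$, depending only on $n$ and $[F:\Q]$, such that $(M_\ell\Delta_\ell)^a$ kills
$H^i(\widetilde X,\OL/p^m)$ for $i<\mathsf d$, and $H^i_c(\widetilde X,\OL/p^m)$ for $i>\mathsf d$. This holds for all $m$
and all neat levels hyperspecial at $\ell\neq p$.
\end{theorem}

(It is stated there for the Shimura variety of the similitude group, of which $\widetilde X$ is a union of components.)
By Hochschild--Serre and duality, it holds with a larger $a$ for twisted coefficients.

Fix $v|p$, above the place $\bar v$ of $F^+$. For an integer $j\gg0$, write
$$\widetilde\rho_j=\rho\eps^j\oplus\rho^{c,\vee}\eps^{1-2n-j}.$$
If $\rho$ has weight $h$, then $\widetilde\rho_j|G_{F_v}$ has a regular weight $\widetilde h_j$. Let $\widetilde V$ be the
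corresponding algebraic representation of $U(n,n)(F^+_{\bar v})=\GL_{2n}(F_v)$. Its invariants under the unipotent radical
$\mathsf U$ of the Siegel parabolic are the factor $V$ of $V_h$ at $v$ and $v^c$, twisted by a power of the norm of the
determinant. This twist of the coefficients twists the Galois representations by $\eps^j$ (see \cite[\S2.2]{ACC}), and we
suppress it. Let $\widetilde Z$ be an $\OL$-form of the centre of the Iwahori--Hecke algebra of $\GL_{2n}(F_v)$. We take it
to be generated by finitely many elements, so divisible by $p$ that they act integrally below. It acts on the cohomology of
$X_K$ through the centre for the Siegel Levi subgroup.

Let $\Rep(G_{F_v})$ now be the scheme of~\cite{WE} in dimension $2n$, for the residual representation of
$\widetilde\rho_j$. Let $\mathcal X_j\subset\Rep(G_{F_v})\times\Spec\widetilde Z$ be the Zariski closure of the pairs
consisting of a semi-stable representation of weight $\widetilde h_j$ and the central character given by its Frobenius
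eigenvalues.

\begin{lemma}\label{alg}
Fix a prime $\q$ of $R_\infty$ and a character of the centre for the Levi subgroup, with values in an extension of its
residue field. Suppose that, for all large $j$, the resulting point lies in $\mathcal X_j$. Then the conclusions of
Proposition~\ref{lgc} hold for $\q$ and this character.
\end{lemma}

\begin{proof}
Let $\mathfrak J\subset\OL[[G_{F_v}]]$ be the intersection of the annihilators of all semi-stable representations with
weights in a fixed interval containing $\widetilde h_j$. Every point of $\mathcal X_j$ is killed by $\mathfrak J$. By
compactness, a finite module killed by $\mathfrak J$ is a subquotient of a lattice in such a representation. So, by Liu's
theorem~\cite{Liu}, a $p$-adic representation killed by $\mathfrak J$ is semi-stable with weights in that interval.

Consider the closed subscheme of the pseudodeformation space coming from representations killed by $\mathfrak J$. The
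weights, and the coefficients of the characteristic polynomial of Frobenius, are bounded functions on its rigid generic
fibre. Locally, the pseudocharacter comes from a family of representations after a proper surjective base change. So these
functions are analytic on the normalization, by~\cite{BC}. By \cite[Theorem~7.4.1]{dJ}, they lie in the normalized ring
with $p$ inverted, and so their graphs are Zariski closed. Hence every $\Qbar_p$-point of $\mathcal X_j$ has weight
$\widetilde h_j$ and the prescribed Frobenius eigenvalues.

For (1), we may argue with closed points of the generic fibre of $R_v^\Box\hot R_{v^c}^\Box$, with the centre adjoined. A
summand of a semi-stable representation is semi-stable. As $j$ grows, the weights and the valuations of the Frobenius
eigenvalues of the two summands of $\widetilde\rho_j$ move in opposite directions. So each summand has the predicted weights
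and eigenvalues.

For (2), $\mathcal X_j$ is $\OL$-flat, and so is its pullback to the lifting ring. Thus $\widetilde\rho_j|G_{F_v}$ lies on
the special fibre of a flat semi-stable lifting ring. Let $\mathscr X_n$ be the Emerton--Gee stack. By
\cite[\S4.8]{EG}, that special fibre is versal for a closed algebraic substack of $\mathscr X_{2n}$ of finite type. The
direct sum map $\mathscr X_n\times\mathscr X_n\to\mathscr X_{2n}$ is representable and of finite type: it parametrizes
involutions, and the diagonal of $\mathscr X_{2n}$ is affine and of finite presentation. So the preimage of this substack
is algebraic, and its reduction lies in $\mathscr X_{n,\mathrm{red}}\times\mathscr X_{n,\mathrm{red}}$. Let $Y_v$ be the
pullback of $\mathscr X_{n,\mathrm{red}}$ to the versal ring $R_v^\Box$. It has the stated dimension, because
$\dim\mathscr X_{n,\mathrm{red}}=[F_v:\Q_p]n(n-1)/2$ \cite[Theorem~6.5.1]{EG}.
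\end{proof}

\begin{lemma}\label{shift}
Fix $m$, a tame level, and a degree $(\mathsf d-1)/2\le i\le\mathsf d-1$. Let $V^\circ$ be the Weyl or dual Weyl lattice in
$V$. Let $K$ be Iwahori above $\bar v$, and small enough at the other places above $p$. Then there are a level for
$U(n,n)$, Iwahori at $\bar v$, and a local system $\mathscr W$ of free $\OL$-modules, of weight $\widetilde V$ at $\bar v$,
such that:
\begin{enumerate}
\item $H^*(\widetilde X,\mathscr W)[1/p]$ is cuspidal.
\item $H^i(X_K,V^\circ/p^m)$ embeds in $H^{\mathsf d}$ of the Siegel boundary stratum with coefficients in $\mathscr W$,
equivariantly for the unramified Hecke algebra and for $\widetilde Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a second place $\bar v'|p$ of $F^+$. At the remaining places above $p$, the integral points of $\mathsf U$ form a
group $\Z_p^u$, and $u\ge(\mathsf d+1)/2$ by (P2). At those places, take the level generated by this group and a principal
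congruence subgroup deeper than $p^m$. The first coordinate of $\Z_p^u$ defines a map from this level onto $\Z/p^m$. Let
$W_m$ be the quotient of $\OL[\Z/p^m]$ by the sum of the group elements. Put
$$\mathscr W=\widetilde V^\circ\otimes\widetilde V'^\circ\otimes W_m,$$
where $\widetilde V^\circ$ is the lattice of the same kind as $V^\circ$, and $\widetilde V'$ is algebraic at $\bar v'$.

Choose the weight of $\widetilde V'$ at one embedding so that any two distinct sums of equally many entries are very far
apart, compared with the weights at the other embeddings. Then no proper Levi subgroup has a cusp form with the right
infinitesimal character, since its central character would have infinite order on the units of $F^+$. This gives (1), as
with the CTG weights of \cite[\S4.3]{ACC}.

The cohomology of the Siegel stratum has as a direct summand the cohomology of $X_K$ with coefficients in
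$R\Gamma(\mathsf U(\OL_{F^+}\otimes\Z_p),\mathscr W)$; see \cite{NT1} or \cite[\S4.2]{ACC}. This complex is a tensor product
over the three sets of places. At $\bar v$ it has $V^\circ$ as a summand in degree $0$. The splitting is restriction to the
trivial subgroup of $\mathsf U$, followed by projection onto the top weight space for the centre of the Levi subgroup. The
same applies at $\bar v'$.

The third factor $R\Gamma(\Z_p^u,W_m)$ has finite cohomology, which in each degree $1,\dots,u$ is a non-zero free
$\OL/p^m$-module. So it is represented by a bounded complex of finite modules, on which a small enough level acts trivially.
It is then the sum of its cohomology groups. Taking the summand $(\OL/p^m)[i-\mathsf d]$ gives the embedding.

At $\bar v$, the embedding is induced by a map
$$\text{c-}\mathrm{Ind}\,(\widetilde V^\circ)^\vee\longrightarrow\text{c-}\mathrm{Ind}\,(V^\circ)^\vee$$
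of compact inductions from the two Iwahori subgroups, given by restricting to the identity Bruhat cell and summing over
$\mathsf U$ (compare \cite[\S2]{CN}). This map is equivariant for the parabolic subgroup. After inverting $p$ it factors
through the Jacquet module, and so intertwines the two centres. Its target is torsion-free, so it is
$\widetilde Z$-equivariant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lgc}]
Let $\q\subset\p$, where $\p$ is $\p_0$ or $\eta$. Fix a central character at $\q$, and suppose that the conclusion fails
for this pair. By (T), it suffices to find Hecke operators which are nilpotent of bounded order on the cohomology at level
$N$, and whose limit does not vanish at the pair.

Choose $\sigma\in\G$ such that $\omega(\sigma)$ has order greater than $2n$, and such that at $\p$ no two eigenvalues of any
$\widetilde\rho_j(\sigma^\gamma)$, $j\gg0$, have ratio $\eps(\sigma)$. For $\p_0$, take the Frobenius of a fixed split
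prime: $\pi$ is generic there, and a large $j$ separates the two summands. For $\eta$, use Proposition~\ref{arc}(3),
noting that $\eps$ takes values in $\mathbf F_p^\times$. Choose split primes $\ell_N$ whose Frobenius elements approximate
$\sigma$. Then the $M_{\ell_N}$ are units, and the limit of the operators $\Delta_{\ell_N}$ does not lie in $\p$.

By Lemma~\ref{alg}, there is a large $j$ for which our point is not in $\mathcal X_j$. Both summands of $\widetilde\rho_j$
are absolutely irreducible at $\q$. Choose finitely many elements of $\G$ which generate a subgroup on which they remain so.
Let $\Gamma'$ be the free profinite product of $G_{F_v}$ and a free group on these elements. It maps to $G_F$ for each $N$.
Let $\widetilde\PP$ be its pseudodeformation ring in dimension $2n$.

The preimage of $\mathcal X_j$ in $\Rep(\Gamma')\times\Spec\widetilde Z$ is closed and stable under conjugation. By invariant
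theory~\cite{WE}, its image in $\Spec(\widetilde\PP\otimes\widetilde Z)$ is closed, and it contains the semi-simple
representation over each point of that image. So some $f_1\in\widetilde\PP\otimes\widetilde Z$ vanishes on the image but not
at our point. Similarly, some $f_2\in\widetilde\PP$ vanishes on the pseudocharacters with at least three constituents, but not
at our point.

Fix $N$. By Hochschild--Serre, we need only treat the groups $H^i(X_K,V^\circ/p^m)$ with $K$ as in Lemma~\ref{shift}. Localize
all cohomology groups at the maximal ideal given by $\widetilde\rho_j$. Their Hecke algebras carry pseudocharacters modulo
ideals of bounded nilpotence degree~\cite{Sch}. So $f_1$ and $f_2$ can be represented on all of them simultaneously by Hecke
operators. Write $\Delta=\Delta_{\ell_N}$. All exponents below are bounded independently of $N$, $m$ and $K$.

The Galois representations of cohomological cusp forms on $U(n,n)$ satisfy local--global compatibility at $v$
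\cite[Theorem~2.3.3]{ACC}. So $f_1$ kills the semi-simple module $H^{\mathsf d}(\widetilde X,\mathscr W)[1/p]$. By
Theorem~\ref{vanish}, a power of $\Delta$ kills both the torsion in $H^{\mathsf d}(\widetilde X,\mathscr W)$ and the group
$H_c^{\mathsf d+1}(\widetilde X,\mathscr W)$. Hence a power of $f_1\Delta$ kills
$H^{\mathsf d}(\partial\widetilde X,\mathscr W)$.

On each boundary stratum, the Hecke algebra acts through that of the Levi subgroup. For every stratum except the Siegel one,
the pseudocharacter is therefore a sum of at least three pseudocharacters, up to bounded nilpotence; see \cite[\S V.4]{Sch} and
\cite[\S2.4]{ACC}. So a power of $f_2$ kills the cohomology of these strata. It follows that a power of $f_1f_2\Delta$ kills
$H^{\mathsf d}$ of the Siegel stratum. By Lemma~\ref{shift}, it kills $H^i(X_K,V^\circ/p^m)$ for $i\ge(\mathsf d-1)/2$.

The pseudocharacter on the boundary cohomology of $X_K$ is reducible, so a power of $f_2$ kills that too. The same conclusion
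therefore holds for $H^i_c$. Finally, the statement to be proved is invariant under duality. Applying the argument to the dual
coefficients and to $\rho^\vee\eps^{1-n}$, and using Poincar\'e duality, we obtain a second operator which deals with the
degrees $i<(\mathsf d-1)/2$. The product of the two operators has the required properties.
\end{proof}

\end{document}
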